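\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\T}{\mathcal{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ten}{\otimes}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\Add}{Add}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Jac}{Jac}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}

\title{On the structure of tame triangulated categories}
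\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By Drozd's theorem, a finite-dimensional algebra is wild unless its indecomposable modules are parametrized by rational curves. We determine how far this remains true for algebraic triangulated categories with finite-dimensional morphism spaces over an algebraically closed field. We prove that if such a category is not wild, its indecomposables are parametrized by curves of genus at most one. We then classify the exceptions to Drozd's statement among the categories whose graded endomorphism algebras are bounded on one side, in particular among proper categories: the only connected exceptions are the bounded derived categories of elliptic curves.
\end{abstract}

\maketitle

\section*{Introduction}

Throughout, $k$ is an algebraically closed field of any characteristic, and $\T$ is a $k$-linear triangulated category with suspension $\Sigma$ such that

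\hspace{.2in}a) the spaces $\Hom_\T(X,Y)$ are finite-dimensional;

\hspace{.2in}b) $\T=\per\A$ for a small dg category $\A$, which we fix.

\noindent Every small algebraic triangulated category with split idempotents satisfies b) \cite{Kel}. For the classification we will also assume

\hspace{.2in}c) for each $X\in\T$, the space $\Hom_\T(X,\Sigma^nX)$ vanishes for $n\ll0$ or for $n\gg0$.

\noindent This holds if $\T$ is proper, or has a bounded $t$-structure, or has a silting object.

When $\T$ has finitely many indecomposables, its structure is governed by Dynkin diagrams, by the work of Xiao--Zhu \cite{XZ} and Amiot \cite{Ami}; see \cite{Mur} for the uniqueness of enhancements. We are concerned with the next case, where the indecomposables vary in families.

A \emph{family} over a $k$-algebra $R$ is an object $M$ of $\per(\A\ten R)$. It defines a functor $M\ten_R-$ from finite-dimensional $R$-modules to $\T$. If $R$ is the ring of an affine variety, the images of the simple modules are the \emph{fibres} $M_x$. A class of objects is \emph{bounded} if there are $a\in\T$ and $n\geq1$ such that each of its members is a direct summand of an $n$-fold extension of copies of $a$. We say that $\T$ is
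\begin{itemize}
\item \emph{tame} if, in each bounded class, all but finitely many isoclasses of indecomposables are fibres of finitely many families over smooth affine curves;
\item \emph{rationally tame} if these curves can be chosen rational;
\item \emph{wild} if there is a family $M$ over $k\langle t_1,t_2\rangle$ such that $M\ten-$ is a \emph{representation embedding}, that is, it preserves indecomposables and reflects isoclasses.
\end{itemize}

The following results are the closest to ours.

\hspace{.2in}(1) Drozd \cite{Dro} proved that the module category of a finite-dimensional algebra is wild or rationally tame. Crawley-Boevey \cite{CB1}, \cite{CB2} refined this and described the families by generic modules.

\hspace{.2in}(2) The same alternative holds for Cohen--Macaulay modules over curve singularities \cite{DG1} and for bounded derived categories of finite-dimensional algebras \cite{BD}. All these proofs use reductions of boxes, which only produce rational curves.

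\hspace{.2in}(3) The alternative fails for triangulated categories in general. If $E$ is an elliptic curve, then $\D^b(\coh E)$ is tame \cite{Ati}, but not rationally tame. Elliptic families also occur over simply elliptic singularities \cite{Kah}. Smooth projective curves of higher genus are wild \cite{DG2}.

\hspace{.2in}(4) Elliptic curves have been recognized inside categories under Calabi--Yau assumptions: by van Roosmalen \cite{vR} for abelian categories, and by Lekili and Perutz \cite{LP} starting from two spherical objects.

This leaves two questions. Which curves can parametrize the objects of a triangulated category that is not wild? And which categories violate Drozd's alternative? Our answers are as follows.

\begin{thmA}
If $\T$ satisfies a) and b) and is not wild, then it is tame, and the parametrizing curves can be chosen of genus $0$ or $1$.
\end{thmA}

\begin{thmB}
If $\T$ satisfies a), b) and c) and is connected, then exactly one of the following holds:
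\begin{enumerate}
\item $\T$ is wild;
\item $\T$ is rationally tame;
\item $\T$ is equivalent, as a dg enhanced category, to $\D^b(\coh E)$ for an elliptic curve $E$.
\end{enumerate}
\end{thmB}

No Serre functor, $t$-structure or smoothness is assumed. In particular, Drozd's alternative holds in its original form whenever $\T$ satisfies c) and $K_0(\T)$ is finitely generated (corollary \ref{K0}). Condition c) cannot be removed from theorem B, as the $2$-periodic derived category of an elliptic curve shows. We do not classify the non-rational tame categories that violate c). It is natural to ask whether they all admit a covering functor from some $\D^b(\coh E)$, as finite categories do from the derived category of a Dynkin quiver \cite{Ami}.

The main step is theorem \ref{key}. We modify an indecomposable object along many generic members of a family, by analogy with Hecke modifications of vector bundles. We then show that a single indecomposable summand of the result remembers the class of the divisor used, in the Jacobian of the parameter curve. This bounds the genus. Applied to two families at once, it also shows that an elliptic family cannot meet its own shifts when c) holds.

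This argument needs a description of objects over function fields, which we obtain without boxes. We use the endofinite objects of Krause \cite{Kra1} (see also \cite{Han}), and coherent functors in the manner of Prest's interpretation functors \cite{Pre}. Theorems \ref{rad} and \ref{struc} are analogues of results obtained for tame algebras by means of boxes \cite{CB2}, \cite{BDZZ}, \cite{BPS}.

Section \ref{sgen} introduces generic objects. Section \ref{srad} describes the morphisms between them when $\T$ is not wild, and section \ref{sstr} deduces the structure of families. Theorem A is proved in section \ref{sgenus} and theorem B in section \ref{sell}.

\section*{Notation and terminology}

The symbol $\ten$ means $\ten_k$, and tensor products of objects over other rings are derived. We write $\D$ for the derived category of $\A$, $\D_R$ for that of $\A\ten R$, and $\T_R=\per(\A\ten R)$. \emph{The symbols $\Hom$ and $\End$ without subscript refer to $\D$}, any action of $R$ being forgotten. We write $\Add X$ for the class of summands of coproducts of copies of $X$.

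A \emph{function field} is a finitely generated extension of $k$. If $K$ is the fraction field of $R$, any finite diagram in $\T_K$ comes from $\T_{R_f}$ for some $f\neq0$. We call this \emph{spreading out}. `Almost all' means all but finitely many.

An object $a\in\T$ \emph{controls} $X\in\D$ if $X$ is a summand of an $n$-fold extension of objects $a\ten W$, with $W$ a vector space. Then a composite of $n$ morphisms which starts at $X$ is zero if each of them vanishes under $\Hom(a,-)$ (the \emph{ghost lemma}). In particular $\Hom(a,X)\neq0$ if $X\neq0$. For $M\in\T_R$, a single $a$ controls all the objects $M\ten_RN$.

For field extensions $K,K'$ of $k$ and objects $X\in\T_K$, $Y\in\T_{K'}$ we put
$$H^n(X,Y)=\Hom_{\T_{K\ten K'}}(X\ten K',\Sigma^nK\ten Y).$$
If one of the fields is the function field of a curve, then $K\ten K'$ is a Dedekind domain or a field. The module $H^n(X,Y)$ is then finitely generated, as one checks on the generators $a\ten K$ and $a'\ten K'$. We write $h^n(X,Y)$ for its rank.

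\section{Generic objects}\label{sgen}

\subsection{Families}

\begin{lem}\label{bc}
Let $R$ be a regular domain of finite type over $k$ with fraction field $K$, and $\Lambda$ a finite-dimensional algebra of finite global dimension. Let $C$ be a complex of $R\ten\Lambda$-modules whose cohomology modules are finitely generated and become projective over $K\ten\Lambda$. For each $n$ there is $f\neq0$ in $R$ such that $H^n(C)_f$ is projective and $H^n(C)\ten_{R\ten\Lambda}N\simeq H^n(C\ten^L_{R\ten\Lambda}N)$ for all $R_f\ten\Lambda$-modules $N$.
\end{lem}

\begin{proof}
The ring $R\ten\Lambda$ is noetherian of finite global dimension $d$. Choose $f$ so that $H^n(C)_f,\dots,H^{n+d}(C)_f$ are projective, and use the K\"unneth spectral sequence.
\end{proof}

With $\Lambda=k$, the lemma applies to the complex of morphisms between two families.

\begin{lem}\label{bounded}
(1) The members of a bounded class are summands of fibres of finitely many families over integral affine varieties.

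(2) The category $\T$ cannot be both tame and wild.
\end{lem}

\begin{proof}
(1) By induction, the $n$-fold extensions of $a$ are cones of morphisms $\Sigma^{-1}M_x\to a$, for finitely many families $M\in\T_R$. By lemma \ref{bc} and noetherian induction, we may assume that $\Hom_{\T_R}(\Sigma^{-1}M,a\ten R)$ has a basis $\varphi_1,\dots,\varphi_m$ and commutes with passage to fibres. The cone of $\sum t_i\varphi_i$ is a family over $R[t_1,\dots,t_m]$ with the required fibres.

(2) For two families over the same variety, the set of points with isomorphic fibres is constructible. Indeed, after stratifying as in (1), the pairs of mutually inverse morphisms form a scheme of finite type. If $\T$ is wild, there is a family $W$ over $\mathbb{A}^2$ whose fibres are indecomposable and pairwise non-isomorphic. They form a bounded class. For a family $M$ over a curve $B$, the constructible set $\{(x,y):W_x\simeq M_y\}$ injects into $B$. So finitely many such sets cannot cover almost all of $\mathbb{A}^2$.
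\end{proof}

\subsection{Coherent functors}

An object $Y\in\D$ is \emph{endofinite} if $\Hom(a,Y)$ has finite length over $\End(Y)$ for all $a\in\T$. We use the following facts from \cite{Kra1}, \cite{Kra2}, \cite{Kra3}.
\begin{itemize}
\item An endofinite object $Y$ is a coproduct of indecomposable endofinite objects with local endomorphism rings.
\item It is pure-injective: the $\T$-module $H_Y=\Hom(-,Y)|_\T$ is injective, and $\Hom(X,Y)\simeq\Hom(H_X,H_Y)$ for all $X\in\D$.
\item If a homological functor $h$ on $\D$ preserves coproducts, every element of $h(X)$ comes from $h(b)$ along a morphism $b\to X$ with $b\in\T$.
\item Call a functor on $\D$ \emph{coherent} if it is the cokernel of $\Hom(\alpha,-)$ for a morphism $\alpha$ of $\T$. Coherent functors preserve coproducts, and are closed under kernels and cokernels.
\end{itemize}
We say that something holds \emph{near $Y$} if there is a coherent functor $\Theta$ with $\Theta(Y)=0$ such that it holds on the full subcategory where $\Theta$ vanishes. This subcategory is closed under summands and contains $\Add Y$.

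\begin{lem}\label{def}
Let $Y$ be endofinite, $E=\End(Y)$, and let $\Psi,\Psi'$ be coherent.

(1) For $u,v:a\to Y$ with $a\in\T$, we have $v\in Eu$ if and only if $v\gamma=0$ for all $\gamma$ in $\T$ with $u\gamma=0$.

(2) Each $E$-submodule of $\Psi(Y)$ is the value at $Y$ of a coherent subfunctor.

(3) Each $E$-linear map $\Psi(Y)\to\Psi'(Y)$ is the value at $Y$ of a natural transformation defined near $Y$. The latter can be chosen surjective or bijective if the map is.
\end{lem}

\begin{proof}
Part (1) follows from the injectivity of $H_Y$. By finiteness of the length, a single $\gamma$ suffices. So $Eu$ is the image of $\Hom(\beta,Y)$, where $\beta$ is the morphism from $a$ to the cone of $\gamma$. Taking finite sums and then quotients gives (2).

By (2), the graph of the map in (3) is the value of a subfunctor $\Xi\subset\Psi\oplus\Psi'$. Let $\Theta$ be the sum of the kernel and the cokernel of $\Xi\to\Psi$. For the last assertion, add the cokernel and, if necessary, the kernel of $\Xi\to\Psi'$.
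\end{proof}

\begin{lem}\label{spec}
Let $R,K,\Lambda$ be as in lemma \ref{bc}. Let $X\in\T_{R\ten\Lambda}$ be such that $\Hom(a,X\ten_RK)$ is projective over $K\ten\Lambda$ for all $a\in\T$. For each coherent $\Psi$ there is $f\neq0$ such that the canonical map
$$\Psi(X)\ten_{R\ten\Lambda}N\to\Psi(X\ten_{R\ten\Lambda}N)$$
is bijective for all $R_f\ten\Lambda$-modules $N$. In particular, whatever holds near $X\ten_RK$ holds for all these objects $X\ten_{R\ten\Lambda}N$, for a suitable $f$.
\end{lem}

\begin{proof}
For representable $\Psi$ this is lemma \ref{bc}, and the general case follows by right exactness. If $\Theta(X\ten_RK)=0$, the finitely generated module $\Theta(X)$ is killed by some $f\neq0$.
\end{proof}

\subsection{Endomorphism rings}\label{ssend}

Let $K$ be a function field. Each $M\in\T_K$ is endofinite. We call \emph{generic object} an indecomposable summand in $\D$ of such an $M$ which does not belong to $\T$.

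Let $G_1,\dots,G_m$ be pairwise non-isomorphic objects, each of which is generic or indecomposable in $\T$. We put
$$\G=\bigoplus G_i,\qquad E=\End(\G),\qquad J=\operatorname{rad}E,\qquad E/J=\prod D_i.$$
Let $a$ control $\G$. The ideal $J$ acts nilpotently on $\Hom(a,\G)$, so it is nilpotent by the ghost lemma. Each $D_i$ is a composition factor of $\Hom(a,\G)$. Hence $M\in\T_K$ has only finitely many isoclasses of indecomposable summands in $\D$.

By lemma \ref{def}, there are coherent functors $\Phi_i$ with $\Phi_i(\G)=D_i$. For each $b\in\T$, near $\G$, the functor $\Hom(b,-)$ has a finite filtration with factors among the $\Phi_i$. This has two consequences:
\begin{itemize}
\item near $\G$, an object controlled by $a$ is zero if all the $\Phi_i$ vanish on it;
\item a morphism of $\Add\G$ is invertible if its images under the $\Phi_i$ are.
\end{itemize}

\begin{prop}\label{lift}
Let $G$ be an indecomposable summand in $\D$ of $M\in\T_K$. Let $D$ be the residue division ring of $\End(G)$ and $Z$ its centre. Then $Z$ embeds in a finite extension of $K$. If $\operatorname{trdeg}Z\leq1$, then $D=Z$ and $G$ lifts to an object of $\T_Z$ such that the composite $Z\to\End(G)\to D$ is the identity.
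\end{prop}

\begin{proof}
Let $\G$ be the sum of representatives of the indecomposable summands of $M$, and $\Phi$ the functor attached to $G$. By lemma \ref{def}, $D$ acts on the right on the non-zero finite-dimensional $K$-vector space $\Phi(M)$. So $Z$ embeds in a finite extension of $K$. Moreover $D$ satisfies a polynomial identity, so it is finite over $Z$ by Kaplansky's theorem. If $\operatorname{trdeg}Z\leq1$, then $D=Z$ by Tsen's theorem.

The kernel $I$ of $Z\ten Z\to Z$ is then projective. Hence the second Hochschild cohomology of $Z$ vanishes, and $Z$ lifts through the nilpotent radical to a subfield of $\End(G)$. Now $Z\ten Z$ acts on the object $G\ten Z$ of $\D_Z$. Since idempotents split, we can form its tensor product with $I$. Let $\tilde G$ be the cone of the morphism from this product to $G\ten Z$. For $b\in\T$, the composite $G\to G\ten Z\to\tilde G$ induces a $Z$-linear bijection $\Hom(b,G)\to\Hom(b,\tilde G)$. So $\tilde G$ lifts $G$.

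The spaces $\Hom(b,\tilde G)$ are finite-dimensional over $Z$, and in $\D_Z$ the object $\tilde G$ is controlled by some $a\ten Z$. Take the cone of a right approximation of $\tilde G$ by a finite sum of copies of $a\ten Z$, and repeat with this cone. By the ghost lemma, the morphism from $\tilde G$ to the $n$-th cone vanishes for large $n$. Its fibre is compact, so $\tilde G$ is compact.
\end{proof}

The \emph{dimension} of a generic object is $\operatorname{trdeg}Z$. It is positive by the proposition. For each generic object $G$ of dimension one we fix a lift to $\T_Z$. The \emph{genus} of $G$ is the genus of the smooth projective curve with function field $Z$.

\subsection{Morphisms factoring through compact objects}

Let $\F$ be the ideal of morphisms of $\D$ which factor through some $b\ten W$, with $b\in\T$ and $W$ a vector space.

\begin{lem}\label{F}
Let $Z$ be the function field of a curve, $K$ a field extension of $k$, $X\in\T_Z$ and $Y\in\T_K$. Put $S=Z\ten K$ and $S^*=\Hom_K(S,K)$.

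(1) There is an exact sequence of $S$-modules
$$0\to H^0(X,Y)\ten_SS^*\to\Hom(X,Y)\to\Tor_1^S(H^1(X,Y),S^*)\to0.$$
Its first term is $\F(X,Y)$ and is divisible. Its last term is isomorphic to the torsion submodule of $H^1(X,Y)$, so it is finite-dimensional over $K$.

(2) All morphisms of $\F(X,Y)$ factor through one morphism $X\to b\ten W$.

(3) There is $u:b\to X$, with $b\in\T$, such that $\varphi u=0$ implies $\varphi\in\F(X,Y)$.
\end{lem}

\begin{proof}
For an $S$-module $L$, put $T^n(L)=\Hom_{\D_Z}(X,\Sigma^nL\ten_KY)$. These functors preserve sums, and $T^n(S)=H^n(X,Y)$. The canonical morphism $S^*\ten_KY\to\Hom_k(Z,Y)$ is invertible, so $T^0(S^*)=\Hom(X,Y)$ by adjunction. A projective resolution of $S^*$ of length one gives the exact sequence. Its first map sends $\varphi\ten\lambda$ to the composite of $\varphi:X\to Z\ten Y$ with $z\ten y\mapsto\lambda(z)y$, where $\lambda\in S^*=\Hom_k(Z,K)$.

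Each of the finitely many generators of $H^0(X,Y)$ factors through some $Z\ten b$. So the first term is contained in $\F(X,Y)$ and has property (2). Conversely, a morphism $b\ten W\to Y$ factors through the $K$-linear evaluation $b\ten\Hom(b,Y)\to Y$. The module $\Hom(X,b\ten K)$ is divisible, by the exact sequence, because $H^1(X,b\ten K)$ is free. So $\F(X,Y)$ is divisible, and its image in the last term is zero. This proves (1) and (2).

By pure-injectivity, $\Hom(X,Y)$ is the $K$-dual of the $S$-module $C=\varinjlim\Hom(b,Y)^*$, where the colimit runs over the morphisms $b\to X$ with $b\in\T$. If $s\neq0$ kills the last term, then $\F(X,Y)=sC^*$ is the orthogonal of the kernel of $s$ on $C$. This kernel is therefore finite-dimensional, and comes from a single $b\to X$.
\end{proof}

If $G$ is generic of dimension one, the divisible module $\F(G,G)$ maps to zero in the residue field $Z$. So it is contained in the radical.

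\section{Radical morphisms between generic objects}\label{srad}

\begin{thm}\label{rad}
If $\T$ is not wild, every non-invertible morphism between generic objects of dimension one belongs to $\F$.
\end{thm}

Suppose that the conclusion fails. We use the notation of \ref{ssend} for a sum $\G$ of generic objects of dimension one such that $J\neq\F(\G,\G)$. We will show that $\T$ is wild. The situation corresponds to the critical boxes of \cite{Dro}, \cite{CB1}.

\subsection{A quotient of the endomorphism ring}

Put $Z=\prod Z_l\subset E$, with idempotents $e_l$. By lemma \ref{F}, $J/(\F+J^2)$ is a non-zero $Z$-bimodule of finite length. A simple quotient $W=e_iWe_j$ of it gives a quotient algebra $B=Z\oplus W$ of $E$, with $W^2=0$. We identify $W$ with a field $K$, which is finite over $Z_i$ and over $Z_j$ and is generated by them.

By lemma \ref{F}(3), the left $E$-module $B$ is a subquotient of some $\Hom(b,\G)$. So $B=\Psi(\G)$ for a coherent functor $\Psi$. Near $\G$, each element of $B$ acts on $\Psi$ on the right, and there is a surjection $\Psi\to\Phi=\bigoplus\Phi_l$. For a $Z_l$-vector space $V$ we have $\Psi(G_l\ten_{Z_l}V)=V\ten_ZB$.

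Put $S_l=Z_l\ten K$. Let $\p_1\subset S_i$, $\p_2\subset S_j$ and $\m\subset K\ten K$ be the kernels of the multiplication maps to $K$. Let $e$ and $f$ be the inseparable degrees of $K$ over $Z_i$ and $Z_j$, and put $\ell=11ef$. Choose a separating element $s\in K$ and put $z=s\ten1-1\ten s$. The separable closure of $Z_i$ in $K$ is the field of $e$-th powers, and similarly for $Z_j$. Hence
$$(K\ten K)/\m^\ell=K[z]/(z^\ell),\quad S_i/\p_1^{\ell/e}=K[x]/(x^{\ell/e}),\quad S_j/\p_2^{\ell/f}=K[y]/(y^{\ell/f}),$$
where $x=z^e$ and $y=z^f$. We obtain a surjection of algebras $B\ten K\to\Gamma\ten K$, with $\Gamma$ defined as follows.
\begin{itemize}
\item If $(i,\p_1)\neq(j,\p_2)$, then $\Gamma$ is the triangular matrix algebra with diagonal entries $k[x]/(x^{\ell/e})$ and $k[y]/(y^{\ell/f})$, and off-diagonal entry $w\,k[z]/(z^\ell)$. We write $\varepsilon_1,\varepsilon_2$ for its diagonal idempotents, so that $w=\varepsilon_1w\varepsilon_2$.
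\item Otherwise $K=Z_i$ and $e=f=1$. Then $\Gamma=k[z,w]/(z^\ell,w^2)$, and we put $\varepsilon_1=\varepsilon_2=1$.
\end{itemize}

\subsection{A family of $\Gamma$-modules}

Let $\Lambda$ be the path algebra of the quiver with five arrows $\varphi_r:r\to0$, for $1\leq r\leq5$. For a representation $V$, let $Q(V)$ be the quotient of the right $\Gamma$-module
$$V_0\ten\varepsilon_1\Gamma\ \oplus\ \bigoplus_{r=1}^5V_r\ten\varepsilon_2\Gamma$$
by the relations $v\ten y^{2r}=\varphi_r(v)\ten wy^r$, for $v\in V_r$. Thus $Q(V)=Q(\Lambda)\ten_\Lambda V$.

For a $k\langle t_1,t_2\rangle$-module $N$, define $V(N)$ by $V_0=N^2$ and $V_r=N$, the five maps being $(1,0)$, $(0,1)$, $(1,1)$, $(1,t_1)$, $(1,t_2)$. This functor is fully faithful.

\begin{lem}\label{Q}
The functor $N\mapsto Q(V(N))$ is a representation embedding.
\end{lem}

\begin{proof}
Grade $\Gamma$ by $\deg z=1$ and $\deg w=2\ell$. Place $V_0$ in degree $0$ and $V_r$ in degree $2\ell-rf$. Then $Q(V)$ is graded. Its quotient by the ideal $(w)$ is
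$$V_0\ten k[x]/(x^{\ell/e})\ \oplus\ \bigoplus_rV_r\ten k[y]/(y^{2r}),$$
and it agrees with this quotient in degrees less than $2\ell$.

Let $g:Q(V)\to Q(V')$ be a graded morphism. It maps $V_0$ to $V'_0$ by some $g_0$. It maps $v\in V_r$ to a sum $\sum_{m\geq r}v'_m\ten y^{m-r}$ with $v'_m\in V'_m$. This sum is killed by $y^{2r}$ modulo $(w)$, so $v'_m=0$ for $m>r$. Thus $g$ restricts to a map $g_r:V_r\to V'_r$, and $(\varphi'_rg_r-g_0\varphi_r)(v)\ten wy^r=0$.

The relations of degree $2\ell+rf$ in $Q(V')$ are the sums
$$\sum_{m\leq r}\bigl(v'_m\ten y^{m+r}-\varphi'_m(v'_m)\ten wy^r\bigr),$$
and $y^{m+r}\neq0$ in $\Gamma$. So $V'_0\ten wy^r$ injects into $Q(V')$, and $(g_r)$ is a morphism of representations. Hence $Q$ is fully faithful as a functor to graded modules.

By \cite{GG}, an indecomposable finite-dimensional graded module remains indecomposable when the grading is forgotten, and its grading is unique up to shift. Since each non-zero $Q(V(N))$ has lowest degree $0$, the lemma follows.
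\end{proof}

\subsection{Proof of theorem \ref{rad}}

Let $P_r$ be the projective right $\Lambda$-module with $P_r\ten_\Lambda V=V_r$. Put
$$U=S_i/\p_1^{\ell/e}\ten P_0,\qquad F_0=\bigoplus_{r=1}^5S_j\ten P_r,\qquad F_1=\bigoplus_{r=1}^5\p_2^{2r}\ten P_r.$$
The module $U\ten_{Z_i}W$ has the summand $K[z]/(z^\ell)\ten P_0$. Define an $S_j\ten\Lambda$-linear map $\bar h$ from $F_1$ to this summand by $y^{2r}\ten v\mapsto z^{fr}\ten\varphi_r(v)$. Here $y$ is lifted to a local generator of $\p_2$.

The map $\varphi\mapsto\Psi(\varphi)(e_j)$ sends $\Hom(G_j,G_i\ten_{Z_i}U)$ onto $U\ten_ZBe_j$. Since $F_1$ is projective, $\bar h$ lifts along this map. By adjunction, the lift defines a morphism $h:G_j\ten_{Z_j}F_1\to G_i\ten_{Z_i}U$ in $\D_{K\ten\Lambda}$. Let $X$ be the cone of
$$(\mathrm{incl},-h):\ G_j\ten_{Z_j}F_1\longrightarrow G_j\ten_{Z_j}F_0\ \oplus\ G_i\ten_{Z_i}U.$$
It is an extension of $G_j\ten_{Z_j}(F_0/F_1)$ by $G_i\ten_{Z_i}U$, so it lies in $\T_{K\ten\Lambda}$.

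The inclusion $F_1\subset F_0$ splits over $Z_j$, so the displayed morphism is a section in $\D$. Consequently $X\in\Add\G$, each $\Hom(a,X)$ is projective over $K\ten\Lambda$, and $\Psi(X)$ is the cokernel of $F_1\ten_ZB\to(F_0\oplus U)\ten_ZB$. Let $I$ be the kernel of $B\ten K\to\Gamma\ten K$. Since $F_1$ and $F_0$ agree away from $\p_2$, this presentation gives an isomorphism of modules over $\Gamma\ten K\ten\Lambda$
\begin{equation}\label{iso}
\Psi(X)/\Psi(X)I\simeq Q(\Lambda)\ten K.
\end{equation}
Moreover $\Phi(X)=U\oplus F_0/F_1$ is killed by $I$.

Choose finitely many $b_l\in I$ with $\Psi(X)I=\sum\Psi(X)b_l$, and elements $\gamma_m\in B\ten K$ lifting a basis of $\Gamma$. They involve only finitely many elements of $B$. Spread out $X$ to $X'\in\T_{R\ten\Lambda}$, where $R$ is the ring of a smooth affine curve. After localizing $R$, we may assume that:
\begin{itemize}
\item the $b_l$ and $\gamma_m$ lie in $B\ten R$;
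\item lemma \ref{spec} holds for all the functors involved;
\item the isomorphism (\ref{iso}) is defined over $R$, and the $\Psi(X')b_l$ map to zero in $\Phi(X')$.
\end{itemize}
Fix a closed point $\lambda$. Near $\G$, define the functor $\bar\Psi(Y)=\Psi(Y)/\sum\Psi(Y)b_l(\lambda)$.

For $Y=X'_\lambda\ten_\Lambda V(N)$ we have $\bar\Psi(Y)\simeq Q(V(N))$. The action of $\Gamma$ is given by the operators $\gamma_m(\lambda)$, so it is natural for all morphisms of $\T$ between such objects. Also $\Phi(Y)$ is naturally a quotient of $\bar\Psi(Y)$. By \ref{ssend}, no non-zero summand of $Y$ is killed by $\bar\Psi$. Lemma \ref{Q} now shows that $N\mapsto X'_\lambda\ten_\Lambda V(N)$ is a representation embedding. Hence $\T$ is wild. \qed

\section{Structure of families}\label{sstr}

\emph{From now on, $\T$ is not wild.}

\subsection{Objects over function fields}

\begin{thm}\label{struc}
All generic objects have dimension one. If $K$ is a function field, each $M\in\T_K$ is isomorphic in $\T_K$ to a finite sum $\bigoplus G_i\ten_{Z_i}V_i$. Here $G_i$ is generic, or indecomposable in $\T$ with $Z_i=k$, and $V_i$ is a $Z_i\ten K$-module of finite dimension over $K$.
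\end{thm}

\begin{proof}
\emph{Step 1: The decomposition exists if the generic summands of $M$ have dimension one.}

In $\D$ we have $M=\bigoplus G_j^{(I_j)}$. Put $V_i=\Phi_i(M)$. The map $\varphi\mapsto\Phi_i(\varphi)(1)$ is a $Z_i\ten K$-linear surjection $\Hom(G_i,M)\to V_i$. We claim that it splits. This is clear if $Z_i=k$.

Let $G_i$ be generic and let $\varphi$ be in the kernel. All components of $\varphi$ are non-invertible. For $G_j$ generic, theorem \ref{rad} and lemma \ref{F}(2) show that the composite $G_i\to G_j^{(I_j)}\to G_j^{I_j}$ lies in $\F$. Its second morphism is a section, being obtained from an inclusion of $Z_j$-vector spaces. So $\varphi\in\F$. Conversely, the divisible module $\F(G_i,M)$ maps to zero in $V_i$. The kernel is therefore $\F(G_i,M)$, which is injective. This proves the claim.

Since $Z_i\ten K$ is hereditary, a splitting lifts to a morphism $V_i\to\RHom(G_i,M)$ in its derived category. By adjunction we get a morphism $\bigoplus G_i\ten_{Z_i}V_i\to M$ in $\D_K$. All the $\Phi_i$ invert it, so it is an isomorphism.

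\emph{Step 2: For $Y\in\T_{k(s)}$, the ring $\End(Y)/\F$ is semisimple.}

Step 1 applies to $Y$ by proposition \ref{lift}. For $G_i$ generic, $V_i$ has finite dimension over $Z_i$. By theorem \ref{rad}, $\End(Y)/\F$ is a product of matrix algebras over these fields $Z_i$.

\emph{Step 3: There is no generic object of dimension at least two.}

Suppose that $G$ is such a summand of $M\in\T_K$, with associated functor $\Phi$. Choose algebraically independent elements $\xi,\eta$ of the centre of its residue ring. They act on $\Phi$ near $M$. Spread out $M$ over a regular ring $R$. We may assume that $V=\Phi(M)$ is free, and that $\Phi(M\ten_RN)=V\ten_RN$, compatibly with the natural operators $\xi$ and $\eta$, for all $R$-modules $N$.

The ring $\tilde R=R[\xi,\eta]\subset\End_R(V)$ is finite over $R$ and contains the polynomial ring $k[\xi,\eta]$. So for a general $\lambda\in k$, there is an irreducible curve in $\operatorname{Spec}\tilde R$ on which $\eta=\lambda$ and $\xi$ is not constant. Let $\q\subset R$ define its image. The element $\nu=\det(\eta-\lambda)$ of $R$ is non-zero. Choose $n$ such that $\nu\neq0$ in $H=R_\q/\q^nR_\q$. The ring $H$ is finite over a subfield $k(s)$, so $Y=M\ten_RH$ lies in $\T_{k(s)}$.

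Let $W$ be the largest summand of the $\tilde R\ten_RH$-module $\Phi(Y)=V\ten_RH$ on which $\eta-\lambda$ is nilpotent and all non-zero polynomials in $\xi$ are invertible. It is stable under $\End(Y)$, and it is non-zero by the choice of $\q$. It is free over the local ring $H$, so $\nu W\neq0$.

Now $W$ is finite-dimensional over both $k(\xi)$ and $k(s)$. So $\End_{k(\xi)}(W)$ is finite-dimensional over $k(s)$, and the divisible bimodule $\F(Y,Y)$ maps to zero in it. By step 2, $W$ is a semisimple $\End(Y)$-module. Since $\eta-\lambda$ is a nilpotent endomorphism of this module, each simple factor of $W$ occurs in the kernel of $\eta-\lambda$. The element $\nu$ acts through $\End(Y)$ and kills this kernel. Hence $\nu W=0$, a contradiction.
\end{proof}

\subsection{Parametrization}

For each generic object $G\in\T_Z$, spread it out to a family $M_G$ over the ring $R_G$ of a smooth affine curve. Apply lemmas \ref{def} and \ref{spec} to the functor $\Phi$ with $\Phi(G)=Z$ and to the action of generators of $R_G$ on it. After localizing, we get $\Phi(M_G\ten_{R_G}N)\simeq N$, with an action of $R_G$ which is natural for morphisms in $\T$. Moreover, $\Phi$ kills no non-zero summand of these objects. So $M_G\ten_{R_G}-$ is a representation embedding.

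\begin{cor}\label{tame}
The category $\T$ is tame, and the parametrizing curves can be chosen among the $\operatorname{Spec}R_G$.
\end{cor}

\begin{proof}
By lemma \ref{bounded} and noetherian induction, it suffices to treat the fibres of a family $M\in\T_R$ over a dense open set. Spread out the decomposition of theorem \ref{struc}. Up to constant summands, $M$ becomes a finite sum of families $M_G\ten_{R_G}N$, where $N$ is an $R_G\ten R$-module which is free of finite rank over $R$. The indecomposable summands of the fibres of $M_G\ten_{R_G}N$ are of the form $M_G\ten_{R_G}R_G/\m^l$, with $\m$ maximal and $l$ at most the rank of $N$. For each $l$, these objects are the fibres of a family over $R_G$.
\end{proof}

\section{The genus of a generic object}\label{sgenus}

\subsection{Generic points}

Let $\Omega$ be an uncountable algebraically closed field of infinite transcendence degree over $k$. Write $X_\Omega=X\ten\Omega$ for $X\in\T$. If $X$ is indecomposable, so is $X_\Omega$.

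Let $G\in\T_Z$ be generic, with projective curve $C$, and put $S=\Omega\ten Z$. The maximal ideals $\p$ of $S$ correspond to the embeddings $p:Z\to\Omega$, that is, to the points of $C(\Omega)\setminus C(k)$. For $k\subset K\subset\Omega$ we have
$$\Pic(K\ten Z)=\Jac_C(K)/\Jac_C(k).$$
Put $G(p,l)=G\ten_ZS/\p^l$ and $G(p)=G(p,1)$. These objects of $\T_\Omega$ are defined over the field $p(Z)$. They are indecomposable, since $\Phi(G(p,l))=S/\p^l$. A morphism $u:X\to G$ with $X\in\T$ induces $u(p):X_\Omega\to G(p)$.

By theorem \ref{struc}, \emph{every indecomposable of $\T_\Omega$ is of the form $X_\Omega$ or $G(p,l)$.}

Let $G'\in\T_{Z'}$ be another generic object. By theorem \ref{rad} and lemma \ref{F}, the torsion of $H^1(G',G)$ is the diagonal bimodule $Z$ if $G'=G$, and is zero if $G'\not\simeq G$. By adjunction, $H^n(G'\ten_{Z'}V,G)=V^*\ten_{Z'}H^n(G',G)$. Therefore
\begin{equation}\label{tors}
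\text{the torsion of }H^1(G'(p,l),G)\text{ is }S/\p^l\text{ if }G'=G,\text{ and }0\text{ if }G'\not\simeq G.
\end{equation}
The modules $H^n(X_\Omega,G)=\Omega\ten\Hom(X,\Sigma^nG)$ are free. For each $Y\in\T_\Omega$, the quotient $H^n(Y,G)/\p H^n(Y,G)$ embeds in $\Hom_{\T_\Omega}(Y,\Sigma^nG(p))$.

Lemma \ref{F}(1) also gives the following description, for $X\in\T$ and $u:X\to G'$:
\begin{equation}\label{coef}
\F(G',G)u\text{ is the least $Z$-subspace }W\text{ with }H^0(G',G)u\subset Z'\ten W.
\end{equation}

\begin{lem}\label{nondeg}
Let $Y\in\T_\Omega$ be such that $H^1(Y,G)$ is torsion-free. For each non-zero $g:\Sigma^{-1}G(p)\to Y$ in $\T_\Omega$, there is $\psi\in H^0(Y,G)$ such that $\psi g\neq0$ in $H^1(G(p),G)$.
\end{lem}

\begin{proof}
Complete $g$ to a triangle $\Sigma^{-1}G(p)\to Y\to\tilde Y\xrightarrow{f}G(p)$, and suppose that $\psi g=0$ for all $\psi$. Then $f$ induces an injection $H^1(G(p),G)\to H^1(\tilde Y,G)$ with torsion-free cokernel, hence a bijection on torsion submodules. By (\ref{tors}), $\tilde Y=G(p)\oplus Y'$ with $H^1(Y',G)$ torsion-free. The restriction of $f$ to $G(p)$ acts invertibly on $S/\p$. It is therefore not nilpotent, so it is invertible. Thus $f$ is a retraction and $g=0$.
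\end{proof}

\begin{cor}\label{sym}
For $X\in\T$, if $H^1(G,X)\neq0$, then $\Hom(X,G)\neq0$. For generic objects $G$ and $G'$, we have $h^n(G,G')>0$ if and only if $h^{1-n}(G',G)>0$.
\end{cor}

\begin{proof}
The first assertion is the lemma for $Y=X_\Omega$. For the second, apply it to $X=\Sigma^{n-1}(M_{G'})_q$ with $q$ a general closed point, and then exchange $G$ and $G'$.
\end{proof}

\subsection{The main inequality}

\begin{thm}\label{key}
Let $G_1,\dots,G_m$ be pairwise non-isomorphic generic objects, of genera $g_1,\dots,g_m$. Let $\G$ be their sum and $J$ the radical of $\End(\G)$. Let $X\in\T$ be indecomposable, and write
$$\Hom(X,\G)/J\Hom(X,\G)=\bigoplus_jZ_j^{r_j}.$$
Then $\sum_{r_j>0}g_j\leq1$.
\end{thm}

\begin{proof}
We may assume that some $r_j$ is positive. Let $W_j\subset\Hom(X,G_j)$ be the $j$-th component of $J\Hom(X,\G)$. Choose morphisms $u_{j,1},\dots,u_{j,r_j}:X\to G_j$ which form a basis modulo $W_j$. Together they generate $\Hom(X,\G)$ over $\End(\G)$. By theorem \ref{rad}, we have $W_j=\sum_{i,a}\F(G_i,G_j)u_{i,a}$.

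Put $S_j=\Omega\ten Z_j$. For each $j$ choose an infinite sequence of embeddings $Z_j\to\Omega$, all these embeddings being algebraically independent of each other. Let $P_j$ consist of the first $n$ of them, and let $I_j\subset S_j$ be the product of the corresponding maximal ideals. The morphisms $u_{j,a}(p)$ define a triangle in $\T_\Omega$
$$\Sigma^{-1}N\xrightarrow{\ v\ }Y\xrightarrow{\ \pi\ }X_\Omega\xrightarrow{\ u\ }N,\qquad N=\bigoplus_j\bigoplus_{p\in P_j}G_j(p)^{r_j}.$$

\emph{Step 1: The functors $L_j$.}

Suppose that $\varphi\in H^1(G_i,G_j)$ vanishes on every morphism $b\to\Sigma^{-1}G_i$ with $b\in\T$. The same then holds for the morphisms $\varphi\ten\lambda:\Sigma^{-1}G_i\to G_j$ of lemma \ref{F}(1). These are zero by pure-injectivity, so $\varphi$ is torsion.

For a given $b$, the elements which vanish on all $b\to\Sigma^{-1}G_i$ form a saturated submodule. Comparing ranks, we find one $b\in\T$ for which this submodule is the torsion submodule, for all $i$ and $j$. By flat base change, the same $b$ works for the modules $H^1(G_i(p),G_j)$. For $Y'\in\T_\Omega$ put
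$$L_j(Y')=\{\varphi\in H^0(Y',G_j)\ :\ \varphi w=0\text{ for all }w:b_\Omega\to Y'\text{ in }\T_\Omega\}.$$
This is an additive functor, and $H^0(Y',G_j)/L_j(Y')$ is torsion-free. If $Y'$ is defined over a subfield $K$, then $L_j(Y')$ comes from a $K\ten Z_j$-module.

\emph{Step 2: For $n$ large, the following two statements hold.}

(i) \emph{The image of $H^0(N,G_j)\to H^0(X_\Omega,G_j)$ is $\Omega\ten W_j$.}

The image is contained in $\Omega\ten W_j$ by (\ref{coef}), and it increases with $n$. If the union of these images were a proper submodule, it would be killed by a non-zero map to a residue field of $S_j$. Such a map is given by a $Z_j$-linear map $\mu:W_j\to\Omega$. For $\varphi\in H^0(G_i,G_j)$, consider the element $(1\ten\mu)(\varphi u_{i,a})$ of $Z_i\ten\Omega$. It would vanish at infinitely many points, so it would be zero. By (\ref{coef}) this forces $\mu=0$. We conclude because $S_j$ is noetherian.

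(ii) \emph{If $w:b_\Omega\to X_\Omega$ satisfies $uw=0$, then $\psi w=0$ for all $\psi\in H^0(X_\Omega,G_j)$.}

The spaces of such $w$ decrease with $n$, so they stabilize. Write an element of the stable space as $\sum c_l\ten w_l$, with $w_l:b\to X$ and with the $c_l\in\Omega$ linearly independent over $k$. The element $\sum c_l\ten u_{i,a}w_l$ of the free $S_i$-module $\Omega\ten\Hom(b,G_i)$ vanishes at infinitely many points. So $u_{i,a}w_l=0$ for all $i,a,l$. Since the $u_{i,a}$ generate $\Hom(X,\G)$, statement (ii) follows.

We fix such an $n$, with $n\geq g_j$ for all $j$.

\emph{Step 3: Computation of $L_j(Y)$.}

Let $A_j\subset H^0(Y,G_j)$ be the image of $H^0(X_\Omega,G_j)$. By (i), it is free with basis the $u_{j,a}\pi$. By (ii), it is contained in $L_j(Y)$.

By the choice of $b$, composition with $v$ maps $L_j(Y)$ into the torsion of $H^1(N,G_j)$. This torsion is $(S_j/I_j)^{r_j}$ by (\ref{tors}). Each torsion element lifts to $H^0(Y,G_j)$, because $H^1(X_\Omega,G_j)$ is torsion-free. The lift has a non-zero multiple in $A_j$, so it lies in $L_j(Y)$. We obtain an exact sequence
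$$0\to A_j\to L_j(Y)\to(S_j/I_j)^{r_j}\to0.$$
For $p\in P_j$ we have $u_{j,a}(p)\pi=0$. So $u_{j,a}\pi$ lies in $I_jH^0(Y,G_j)$, and hence in $I_jL_j(Y)$. It follows that
$$A_j=I_jL_j(Y).$$
At the primes dividing $I_j$, the fibre of $L_j(Y)$ thus has dimension $r_j$, which is its rank. At the other primes, $L_j(Y)$ agrees with $A_j$. So $L_j(Y)$ is projective, and $L_j(Y)\simeq(I_j^{-1})^{\oplus r_j}$.

\emph{Step 4: A single indecomposable summand of $Y$ carries all the $L_j(Y)$.}

Let $\epsilon$ be an idempotent endomorphism of $Y$ in $\T_\Omega$. It preserves $I_jL_j(Y)=A_j$. So for each $\psi\in H^0(X_\Omega,G_j)$, the element $\psi\pi\epsilon$ lies in $A_j$, and therefore $\psi\pi\epsilon v=0$. Lemma \ref{nondeg}, applied to each summand of $\Sigma^{-1}N$, gives $\pi\epsilon v=0$. Hence $\pi\epsilon=\epsilon'\pi$ for some endomorphism $\epsilon'$ of $X_\Omega$.

Since $X_\Omega$ is indecomposable, $\epsilon'$ is nilpotent or invertible. It induces the action of $\epsilon$ on $\bigoplus A_j$. So $\epsilon$ acts either as $0$ on all the $L_j(Y)$, or as $1$ on all of them. Thus $Y$ has an indecomposable summand $Y'$ such that $L_j(Y')=L_j(Y)$ for all $j$.

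\emph{Step 5: Conclusion.}

By theorem \ref{struc}, $Y'$ is defined over a subfield $K\subset\Omega$ of transcendence degree at most one. So the determinant of each $L_j(Y')$ comes from $\Pic(K\ten Z_j)$. By step 3, this determinant is the class of the divisor $r_jP_j$. Hence the point $(r_j[P_j])_j$ of the product of the Jacobians, taken over the $j$ with $r_j>0$, is defined over $K$. Here we normalize the degrees by base points defined over $k$.

But $([P_j])_j$ is a generic point of this product, since $n\geq g_j$ and the points are independent. Multiplication by $r_j$ is an isogeny. So the product has dimension at most one.
\end{proof}

\subsection{Proof of theorem A}

Let $G$ be generic. Choose an indecomposable $X\in\T$ with $\Hom(X,G)\neq0$. The radical of $\End(G)$ is nilpotent, so theorem \ref{key} with $m=1$ shows that $G$ has genus at most one. We conclude by corollary \ref{tame}. \qed

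\medskip
We call \emph{elliptic} a generic object of genus one. The case $m=2$ of theorem \ref{key} reads as follows.

\begin{cor}\label{order}
Let $G$ and $G'$ be non-isomorphic elliptic objects and let $X\in\T$ be indecomposable. Then
$$\Hom(X,G')=\Hom(G,G')\Hom(X,G)\quad\text{or}\quad\Hom(X,G)=\Hom(G',G)\Hom(X,G').$$
\end{cor}

\section{The elliptic case}\label{sell}

In this section $\T$ is not wild and satisfies c).

\begin{thm}\label{split}
If $\T$ is not rationally tame, then $\T\simeq\D^b(\coh E)\times\T'$ for an elliptic curve $E$.
\end{thm}

By theorem A and corollary \ref{tame}, the hypothesis provides an elliptic object. We will construct two spherical objects from it.

\subsection{Elliptic objects have no self-extensions}

\begin{prop}\label{simple}
Let $G\in\T_Z$ be elliptic. Then $H^1(G,G)=Z$ and $H^n(G,G)=0$ for $n\neq1$. For each indecomposable $X\in\T$, there is at most one $n$ with $\Hom(X,\Sigma^nG)\neq0$.
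\end{prop}

\begin{proof}
Apply c) to an object $a$ such that $G$ lies in the thick subcategory generated by $a\ten Z$. We see that the $\Sigma^nG$ are pairwise non-isomorphic, and that the set
$$\Delta=\{n:h^n(G,G)>0\}$$
is bounded on one side. By corollary \ref{sym}, $\Delta$ is stable under $n\mapsto1-n$, so it is finite. For $n\neq0$, lemma \ref{F} shows that $\Hom(G,\Sigma^nG)\neq0$ if and only if $n\in\Delta$. We claim that $\Delta$ is empty.

Otherwise let $s\leq0$ be its minimum, so that $1-s$ is its maximum. Write $M=M_G$. For almost all closed points $q$, the indecomposable $M_q$ has non-zero morphisms to $\Sigma^sG$ and to $\Sigma^{1-s}G$. Apply corollary \ref{order} to these two objects. Since $2s-1<s$, there is no non-zero morphism $\Sigma^{1-s}G\to\Sigma^sG$. So the morphisms $M_q\to\Sigma^{1-s}G$ are sums of morphisms factoring through $\Sigma^sG$. Hence $1-2s\in\Delta$, which forces $s=0$. Thus for almost all $q$ we have
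\begin{equation}\label{fac}
\Hom(M_q,\Sigma G)=\Hom(G,\Sigma G)\Hom(M_q,G).
\end{equation}

Let $J$ be the radical of $\End(G)$. Since $J$ is nilpotent and $\Hom(G,\Sigma G)\neq0$, there is $w:b\to G$ with $b\in\T$ such that
$$\Hom(G,\Sigma G)w\neq0\quad\text{and}\quad\Hom(G,\Sigma G)Jw=0.$$
Spread out $w$, $H^0(G,G)$ and $H^1(G,G)$ in the first variable. For almost all $q$, the fibres of the last two at $q$ are $\Hom(M_q,G)$ and $\Hom(M_q,\Sigma G)$. By (\ref{coef}), for almost all $q$ we get
$$\Hom(M_q,G)w_q\subset Jw\quad\text{and}\quad\Hom(M_q,\Sigma G)w_q\neq0.$$
This contradicts (\ref{fac}).

So $\Delta$ is empty and all the $H^n(G,G)=H^1(G,\Sigma^{n-1}G)$ are torsion. This gives the first assertion. By lemma \ref{F}, we now have $\End(G)=Z$ and $\Hom(G,\Sigma^nG)=0$ for $n\neq0$. The second assertion follows from corollary \ref{order}.
\end{proof}

\subsection{A second elliptic object}

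\begin{prop}\label{pair}
For each elliptic $G$, there is an elliptic $G'$ such that $h^0(G',G)=1$ and $h^n(G',G)=0$ for $n\neq0$.
\end{prop}

\begin{proof}
Choose an indecomposable $X\in\T$ such that $r=\dim_Z\Hom(X,G)$ is positive and minimal, and choose $u:X\to G$ non-zero. Let $P$ be a non-empty finite set of independent embeddings $Z\to\Omega$, with ideal $I\subset S$. The morphisms $u(p)$ define a triangle
$$Y\xrightarrow{\ \pi\ }X_\Omega\to\bigoplus_{p\in P}G(p)\to\Sigma Y.$$
By proposition \ref{simple}, we have $H^n(Y,G)=0$ for $n\neq0$, and an exact sequence
$$0\to H^0(X_\Omega,G)\to H^0(Y,G)\to S/I\to0.$$
For $p\in P$, we have $u\notin\p H^0(X_\Omega,G)$ but $u\pi\in\p H^0(Y,G)$. So the sequence does not split at $\p$. Hence $H^0(Y,G)$ is projective of rank $r$, with determinant $[P]\neq0$ in $\Pic S$.

We claim that $Y$ is indecomposable. For an indecomposable $Y'$ of $\T_\Omega$, the rank $h^0(Y',G)$ is zero or at least $r$. This is clear if $Y'$ comes from $\T$. If $Y'=G'(y,l)$, the rank is $l$ times the dimension of $\Hom((M_{G'})_q,G)$ for general $q$. Therefore $Y=Y'\oplus Y''$, with $Y'$ indecomposable and $H^n(Y'',G)=0$ for all $n$. By lemma \ref{nondeg}, all morphisms $\Sigma^{-1}G(p)\to Y''$ vanish. So $Y''$ is a summand of $X_\Omega$, and $Y''=0$.

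Since $[P]\neq0$, the object $Y$ does not come from $\T$. So $Y=G'(y,l)$ for a generic object $G'\in\T_{Z'}$. The class $[P]$ is then defined over $y(Z')$. This gives a non-constant map from the curve of $G'$ to the Jacobian of the curve of $G$. Hence $G'$ is elliptic. It remains to show that $r=1$.

Suppose that $r\geq2$. By lemma \ref{def}(1), there are an indecomposable $c\in\T$, a morphism $\gamma:c\to X$ and a morphism $u':X\to G$ such that $u\gamma=0$ and $u'\gamma\neq0$. Choose $P$ with more than $\dim_k\Hom(c,X)$ elements. Then $\gamma$ lifts to $Y$, so $\Hom_{\T_\Omega}(c_\Omega,Y)\neq0$. Since $\Hom(c,G)\neq0$, counting dimensions in the long exact sequence gives $\Hom_{\T_\Omega}(c_\Omega,\Sigma Y)\neq0$. Thus both $\Hom(c,G')$ and $\Hom(c,\Sigma G')$ are non-zero. This contradicts proposition \ref{simple} for $G'$.
\end{proof}

\subsection{Proof of theorem \ref{split}}

We use the following result of Lekili and Perutz \cite[Theorem C]{LP}, valid over any field. Let $L$ and $O$ be two objects of a dg category whose graded morphism spaces are spanned by the identities, a morphism $\alpha:L\to O$ of degree $0$, a morphism $\beta:O\to L$ of degree $1$, and the non-zero products $\alpha\beta$ and $\beta\alpha$. Then the full dg subcategory on $L$ and $O$ is quasi-equivalent to the one on $\mathcal{O}_E$ and $\mathcal{O}_\sigma$. Here $E$ is a possibly singular Weierstrass cubic and $\sigma$ is its point at infinity. These two sheaves generate $\per E$.

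In steps 1 to 3 we assume that $k$ is uncountable or that $\T$ is proper.

\emph{Step 1: A cubic curve.}

Let $G$ and $G'$ be as in proposition \ref{pair}, with families $M$ and $M'$. By corollary \ref{sym}, $h^n(G,G')$ is non-zero exactly for $n=1$. Apply lemma \ref{nondeg} to $Y=(M'_q)_\Omega$ for general $q$. The module $H^0(Y,G)$ is free of rank one, and $H^1(G(p),G)=S/\p$ is one-dimensional. So $h^1(G,G')=1$, and the composite $G(p)\to\Sigma Y\to\Sigma G(p)$ of the two generators is non-zero. Exchanging the roles of $G$ and $G'$ shows that the other composite is generically non-zero too. By proposition \ref{simple}, the graded endomorphism spaces of $G(p)$ and of $G'(p')$ have dimension one in degrees $0$ and $1$, and vanish in the other degrees.

By lemma \ref{bc}, these properties pass to the fibres $L=M'_q$ and $O=M_x$, provided that $(q,x)$ satisfies countably many non-empty open conditions. Finitely many suffice if $\T$ is proper. We choose such closed points, with moreover $\Hom(M_x,\Sigma G)=0$. The thick subcategory $\C$ generated by $L$ and $O$ is then equivalent to $\per E$, with $M_x$ corresponding to $\mathcal{O}_\sigma$.

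\emph{Step 2: The cubic $E$ is smooth.}

Let $B$ be a smooth affine neighbourhood of $\sigma$ in $E$, with function field $K$. Let $N$ be the family over $B$ of the skyscraper sheaves, viewed in $\T$. Consider the complex of morphisms from $N$ to $M$ over $B\times\operatorname{Spec}R_G$. It has finitely generated cohomology modules, and its derived fibre at $(\sigma,x)$ is $k\oplus k[-1]$. Over the regular local ring of this point, it is therefore a complex of two free modules of rank one, in degrees $0$ and $1$, whose differential is a non-unit $f$.

The function $f$ does not vanish identically on $B\times\{x\}$, because distinct skyscraper sheaves are orthogonal. It does not vanish identically on $\{\sigma\}\times\operatorname{Spec}R_G$, because $\Hom(M_x,\Sigma G)=0$. So its divisor has a component which dominates both factors. Hence $H^1(N_K,G)$ has non-zero torsion, where $N_K$ is the generic fibre of $N$.

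By theorem \ref{struc} and (\ref{tors}), $N_K$ has a non-zero summand $G\ten_ZV$ in $\T_K$. The endomorphism ring of $N_K$ in $\T_K$ is $K$, so $V$ has dimension one over $K$. Thus $Z$ embeds in $K$. By L\"uroth's theorem $E$ is not rational, so it is smooth.

\emph{Step 3: The subcategory $\C$ is a factor of $\T$.}

The inclusion of $\C$ extends to a fully faithful functor $F:\D(\operatorname{Qcoh}E)\to\D$ which preserves coproducts. Let $G_1$ and $G_2$ be the images of the generic skyscraper sheaf and of the generic line bundle of degree $0$. Their endomorphism rings are isomorphic to the function field of $E$, so they are elliptic objects. Recall that each object of $\D(\operatorname{Qcoh}E)$ is the sum of its shifted cohomology sheaves.

Let $X\in\T$. The functor $\RHom(X,F-)$ is of the form $R\Gamma(E,\mathcal{X}\ten^L-)$ for an object $\mathcal{X}$ of $\D(\operatorname{Qcoh}E)$. Suppose that its $n$-th cohomology sheaf is non-zero. If the generic stalk of this sheaf is non-zero, then $\Hom(X,\Sigma^nG_1)\neq0$. Otherwise it is a torsion sheaf, and $\Hom(X,\Sigma^nG_2)\neq0$. By proposition \ref{simple}, $\mathcal{X}$ is bounded. So $\bigoplus_n\Hom(X,\Sigma^nA)$ is finite-dimensional for each $A\in\C$. Since $E$ is smooth and projective, the restriction of $\Hom(X,-)$ to $\C$ is representable \cite{BvdB}. We obtain a triangle
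$$X'\to X\to A\to\Sigma X'$$
with $A\in\C$ and $\Hom(X',\C)=0$.

We claim that $\Hom(\C,X')=0$. We have $\Hom(X',\Sigma^nG_i)=0$ for all $n$ and $i$. So $H^n(G_i,X')=0$ by corollary \ref{sym}. Let $\mathcal{Y}$ be the image of $X'$ under the right adjoint of $F$. A cohomology sheaf of $\mathcal{Y}$ with non-zero torsion would give a non-zero element of some $H^n(G_2,X')$. One with non-zero generic stalk would give a non-zero element of some $H^n(G_1,X')$. Hence $\mathcal{Y}=0$, as claimed. The triangle therefore splits, and $\T$ is the product of $\C$ and its orthogonal.

\emph{Step 4: Arbitrary fields.}

The families and isomorphisms used in lemma \ref{bounded}(1) and corollary \ref{tame} are compatible with extension of the ground field. So $\T_\Omega$ is tame over $\Omega$, hence not wild. It satisfies c).

Let $G\in\T_Z$ be elliptic, and let $\tilde Z$ be the fraction field of $\Omega\ten Z$. Over the ground field $\Omega$, consider the object $\tilde G=G\ten_Z\tilde Z$. The modules $H^n(\tilde G,\tilde G)$ are localizations of the $\Omega\ten H^n(G,G)$. By proposition \ref{simple} and lemma \ref{F}, the endomorphism ring of $\tilde G$ is $\tilde Z$. So $\tilde G$ is an elliptic object for $\T_\Omega$. Steps 1 to 3 give a decomposition $\T_\Omega=\C\times\C'$, where $\C$ is the derived category of an elliptic curve over $\Omega$.

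Indecomposables of $\T$ stay indecomposable over $\Omega$, and they generate $\T_\Omega$. Hence $\T=\T_1\times\T_2$ with $(\T_1)_\Omega=\C$. The category $\T_1$ is proper and not wild. If all its generic objects had genus $0$, then $\C$ would be rationally tame, by the same compatibility. This is impossible: in a family over a rational curve, the determinant of the fibres is constant, whereas the skyscraper sheaves of points form a bounded class and have distinct determinants. So $\T_1$ has an elliptic object, and steps 1 to 3 apply to $\T_1$. \qed

\subsection{Proof of theorem B and an application}

Suppose that $\T$ is connected and neither wild nor rationally tame. Then $\T\simeq\D^b(\coh E)$ by theorem \ref{split}. The three cases exclude each other: $\D^b(\coh E)$ is tame by Atiyah's classification \cite{Ati}, we have just seen that it is not rationally tame, and tame categories are not wild by lemma \ref{bounded}. \qed

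\begin{cor}\label{K0}
Let $\T$ be a category satisfying a), b) and c) such that $K_0(\T)$ is finitely generated. Then $\T$ is wild or rationally tame.
\end{cor}

\begin{proof}
The group $K_0(\D^b(\coh E))$ contains $E(k)$, which is not finitely generated. So the conclusion of theorem \ref{split} is impossible.
\end{proof}

For bounded derived categories of finite-dimensional algebras, this recovers the alternative of \cite{BD}. It also applies to $\per A$ for every dg algebra $A$ whose cohomology is finite-dimensional in each degree and vanishes in positive degrees.

\begin{thebibliography}{99}
\bibitem{Ami} C. Amiot, \emph{On the structure of triangulated categories with finitely many indecomposables}, Bull. Soc. Math. France \textbf{135} (2007), 435--474.
\bibitem{Ati} M. F. Atiyah, \emph{Vector bundles over an elliptic curve}, Proc. London Math. Soc. \textbf{7} (1957), 414--452.
\bibitem{BDZZ} R. Bautista, Yu. Drozd, X. Zeng and Y. Zhang, \emph{On Hom-spaces of tame algebras}, Cent. Eur. J. Math. \textbf{5} (2007).
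\bibitem{BPS} R. Bautista, E. P\'erez and L. Salmer\'on, \emph{On generic bricks over tame algebras}, arXiv:2408.16127.
\bibitem{BD} V. Bekkert and Yu. Drozd, \emph{Tame-wild dichotomy for derived categories}, arXiv:math/0310352.
\bibitem{BvdB} A. Bondal and M. Van den Bergh, \emph{Generators and representability of functors in commutative and noncommutative geometry}, Mosc. Math. J. \textbf{3} (2003), 1--36.
\bibitem{CB1} W. Crawley-Boevey, \emph{On tame algebras and bocses}, Proc. London Math. Soc. \textbf{56} (1988), 451--483.
\bibitem{CB2} W. Crawley-Boevey, \emph{Tame algebras and generic modules}, Proc. London Math. Soc. \textbf{63} (1991), 241--265.
\bibitem{Dro} Yu. Drozd, \emph{Tame and wild matrix problems}, Lecture Notes in Math. \textbf{832}, Springer, 1980, 242--258.
\bibitem{DG1} Yu. Drozd and G.-M. Greuel, \emph{Tame-wild dichotomy for Cohen--Macaulay modules}, Math. Ann. \textbf{294} (1992), 387--394.
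\bibitem{DG2} Yu. Drozd and G.-M. Greuel, \emph{Tame and wild projective curves and classification of vector bundles}, J. Algebra \textbf{246} (2001), 1--54.
\bibitem{GG} R. Gordon and E. L. Green, \emph{Graded Artin algebras}, J. Algebra \textbf{76} (1982), 111--137.
\bibitem{Han} Z. Han, \emph{A note on generic objects and locally finite triangulated categories}, arXiv:1412.1159.
\bibitem{Kah} C. Kahn, \emph{Reflexive modules on minimally elliptic singularities}, Math. Ann. \textbf{285} (1989), 141--160.
\bibitem{Kel} B. Keller, \emph{On differential graded categories}, Proc. ICM Madrid, Vol. II, Eur. Math. Soc., 2006, 151--190.
\bibitem{Kra1} H. Krause, \emph{Decomposing thick subcategories of the stable module category}, Math. Ann. \textbf{313} (1999), 95--108.
\bibitem{Kra2} H. Krause, \emph{Smashing subcategories and the telescope conjecture -- an algebraic approach}, Invent. Math. \textbf{139} (2000), 99--133.
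\bibitem{Kra3} H. Krause, \emph{Coherent functors in stable homotopy theory}, Fund. Math. \textbf{173} (2002), 33--56.
\bibitem{LP} Y. Lekili and T. Perutz, \emph{Arithmetic mirror symmetry for the 2-torus}, arXiv:1211.4632.
\bibitem{Mur} F. Muro, \emph{Enhanced finite triangulated categories}, arXiv:1810.10068.
\bibitem{Pre} M. Prest, \emph{Purity, spectra and localisation}, Cambridge University Press, 2009.
\bibitem{vR} A.-C. van Roosmalen, \emph{Abelian 1-Calabi--Yau categories}, Int. Math. Res. Not. (2008).
\bibitem{XZ} J. Xiao and B. Zhu, \emph{Locally finite triangulated categories}, J. Algebra \textbf{290} (2005), 473--490.
\end{thebibliography}

\end{document}
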